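\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\qu}{\mathbf H}
\newcommand{\CP}{\mathbf{CP}^2}
\newcommand{\CPb}{\overline{\mathbf{CP}}{}^2}
\newcommand{\Sp}{\mathbb S}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\widetilde{\mathcal M}}
\newcommand{\B}{\widetilde{\mathcal B}}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}

\begin{document}

\title[A non-vanishing instanton invariant]{A non-vanishing instanton
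invariant for simply connected 4--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A mod 2 count of instantons coupled to quaternionic spinors is shown to be
non-zero on every simply connected non-spin 4--manifold with $b^+\ge2$.
This gives an orbifold Bogomolov--Miyaoka--Yau type inequality for smooth
4--manifolds with arbitrary intersection form. It also gives Seifert fibred
integral homology 3--spheres with arbitrarily large integral surgery number.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Lim}, Lim obtained an invariant of homology 3--spheres from
Seiberg--Witten equations for an $SU(2)$--connection and a section of the
real bundle $S\otimes_{\qu}E$. The determinant line of the real Dirac
operator is non-orientable, so that solutions can only be counted mod 2. We
show that in dimension four this non-orientability forces instantons to
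exist. Using the limit of Lim's equations for small spinors, we define a
mod 2 count of $SO(3)$--instantons with $w_2=w_2(X)$ and charge
$(3b^++b^-)/4$. Donaldson's invariants vanish on a connected sum of two
manifolds with $b^+>0$. Our count equals 1 on \emph{every} simply connected
non-spin 4--manifold with $b^+\ge2$. It therefore constrains smooth
4--manifolds which are not definite, not spin, and have no non-zero
Seiberg--Witten invariant. For example, if $H_1(W;\Z)$ has no 2--torsion and
$\partial W$ consists of lens spaces $L(p_i,1)$, then
\[
\sum_i\Bigl(1-\frac1{p_i}\Bigr)\le 3b^+(W)+b^-(W).
\]
When $b_1=0$ and $b^+=1$ this is the inequality $e_{\rm orb}\ge0$ for
singularities of type $A$. That inequality is known for projective surfaces
with $\pm K$ nef \cite{Mi,KM}. Koll\'ar \cite{Ko} proposed a smooth version
for $b_2=1$, and Jo and Park \cite{JP} study symplectic versions. Here $b^-$
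is arbitrary and only a smooth structure is needed. The closest constraint
on indefinite non-spin 4--manifolds that we know is due to Daemi, Liu and
Miller Eismeier \cite{DLM}. They use Fr\o yshov's invariant $q_3$ to find
homology spheres of large surgery number, and they observe that no invariant
obeying their inequality can do this for Seifert fibred spaces. (Golla and
Kegel \cite{GK} have found lens spaces which need three integral surgeries.)
We show that the Seifert sphere $\Sigma(2,3,7,43,\dots)$ with $N$ fibres
needs at least $(N-3)/3$ integral surgeries.

Stiefel--Whitney classes of the real Dirac index were first used by Donaldson
\cite{D1}, and for $w_2=w_2(X)\ne0$ by Akbulut, Mrowka and Ruan \cite{AMR}.
Fintushel and Stern \cite{FS2} saw that the first of these classes gives
invariants which survive a connected sum with $S^2\times S^2$. Sasahira
\cite{S1,S2} proved in this way that $2\CP\#\CPb$ has a non-zero invariant,
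starting from the same instanton on $\CP$ as we do, and developed a
corresponding Floer theory. Counting instantons which carry harmonic spinors
is an idea of Pidstrigach and Tyurin \cite{PT}. The use of orbifold
instantons of small energy goes back to \cite{FS1}.

Section~\ref{setup} sets up the equations. The invariant is defined in
section~\ref{results}, where the main results are stated as
Theorems~\ref{thm1} and~\ref{thm2}. Sections~\ref{compact}--\ref{proof2}
contain the proofs. The standard compactness, transversality and gluing
theorems for instantons are taken from \cite{DK} and \cite{D2}.

\section{Quaternionic spinors in 4--dimensions}\label{setup}

\noindent\textbf{Standing Convention}\quad\textit{All 4--manifolds are smooth,
connected and oriented unless we say otherwise, and $X$ is closed and simply
connected. We call $X$ admissible if it is non-spin with $b^+\ge2$, or if
$X=\CP$.}
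\medskip

Let $V\to X$ be an $SO(3)$--bundle with $w_2(V)=w_2(X)$. It is determined by
its \emph{charge} $\kappa=-p_1(V)/4\in\Z-\sigma(X)/4$. The frame bundle of
$TX\oplus V$ lifts to $({\rm Spin}(4)\times Sp(1))/\pm1$, uniquely up to
isomorphism. The spinor bundles $S^\pm$ and a quaternionic line bundle $E$
with ${\rm ad}\,E=V$ may exist only locally, but
\[
\Sp^\pm=S^\pm\otimes_{\qu}E
\]
are globally defined oriented real bundles of rank 4. We have
$\Lambda^2\Sp^+=\Lambda^+\oplus V$ and $w_2(\Sp^+)=w_2(X)$. The structures for
different charges are isomorphic on the complement of a point. We identify
the frame bundles of different metrics by positive symmetric automorphisms
of $TX$, so that $\Sp^\pm$ do not depend on the metric.

The gauge group $\G$ has fibre $Sp(1)$, which acts simply transitively on the
unit sphere in each fibre of $\Sp^+$. Every automorphism of $V$ over the
complement of a finite set lifts to such a gauge transformation, since this
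complement is simply connected. Connections are of class $L^2_3$. An
\emph{instanton} is a connection $A$ on one of the bundles $V$ with $F_A^+=0$.
Its \emph{energy} is the measure $d\kappa_A$ proportional to $|F_A|^2$,
normalized so that the total mass is $\kappa$. Each connection has a real
Dirac operator $D_A\colon L^2_1(\Sp^+)\to L^2(\Sp^-)$.

\begin{lemma}\label{index}
The index of $D_A$ is $-\kappa-\sigma(X)/4$. If $A$ is an instanton then
\begin{equation}\label{weitz}
\|D_A\Phi\|_{L^2}^2=\|\nabla_A\Phi\|_{L^2}^2+\frac14\int_X{\rm scal}\,|\Phi|^2.
\end{equation}
\end{lemma}

\begin{proof}
As in \cite[Lemma 2.1]{Lim}, the complexification of $D_A$ is the Dirac
operator on $S\otimes_{\C}E$. Apply the index theorem and the Weitzenb\"ock
formula, in which $F_A$ enters only through $F_A^+$.
\end{proof}

Fix an embedded arc $\Gamma\subset X$. A \emph{framing} of $A$ is a parallel
unit section $u$ of $\Sp^+$ along $\Gamma$. The group $\G$ acts freely on pairs
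$(A,u)$. Let $\M_\kappa$ be the moduli space of framed instantons. Near any
point with $H^2_A={\rm coker}\,d_A^+=0$, reducible or not, it is a manifold of
dimension $8\kappa-3b^+$. We shall work with the charge
\[
k=k(X)=\frac{3b^++b^-}4=b^+-\frac{\sigma}4,
\]
for which
\begin{equation}\label{dims}
\dim\M_k=2b_2+b^+,\qquad {\rm index}\,D_A=-b^+.
\end{equation}

A \emph{carrier} for $x\in H_2(X;\Z)$ is a compact connected codimension zero
submanifold $K\ne X$, with an interior base point $y$ and a lift of $x$ to
$H_2(K;\Z)$. Let $\B(K)$ be the Hilbert manifold of gauge classes of pairs
consisting of a connection over $K$ and a unit vector in $\Sp^+_y$. There is a
universal version of $\Sp^+$ over $\B(K)\times K$, and the slant product of
its Euler class with $x$ is a class $\mu(x)\in H^2(\B(K);\Z)$. This class is
additive in $x$ and natural under restriction. Let $\LL_x\to\B(K)$ be a smooth
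Hermitian line bundle with first Chern class $\mu(x)$.

\begin{defn}\label{layout}
A \emph{layout} for $x_1,\dots,x_n\in H_2(X;\Z)$ consists of an arc $\Gamma$
and the following.
\begin{enumerate}
\item Carriers $K_i$ for the $x_i$, whose base points $y_1,\dots,y_n$ lie on
$\Gamma$ in this order. No point of $X$ may lie in three carriers, and no
point of $\Gamma$ in two.
\item More than $5k$ disjoint closed coordinate balls $B_j'$, which miss the
carriers and have their centres $c_j$ on $\Gamma$. Each comes with a smaller
closed concentric ball $B_j$ and a smooth function $\beta_j\colon X\to[0,1]$
which is supported in $B_j'$ and equals 1 near $B_j$.
\end{enumerate}
\end{defn}

Layouts exist: take surfaces in general position, join them to $\Gamma$ by
arcs, and thicken.

Over each $B_j$ fix $S^\pm$, and fix a unit spinor $\psi_j\in S^+_{c_j}$. Given
$(A,u)$, write $u(c_j)=\psi_j\otimes e$ and extend $e$ over $B_j$ by parallel
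transport along rays. Then $\phi\mapsto\phi\otimes e$ identifies $S^\pm$ with
$\Sp^\pm$ over $B_j$, in a gauge equivariant way. Fix a smooth function
$\chi\colon\R\to[0,1]$ which is 1 on $(-\infty,\frac14]$ and 0 on
$[\frac12,\infty)$, and put
\begin{equation}\label{cutoff}
t_j=\chi\Bigl(\int_X\beta_j\,d\kappa_A\Bigr).
\end{equation}

\begin{defn}
\emph{Data} for a layout consist of a metric, smooth sections $\sigma_i$ of
$\LL_{x_i}$, and continuous sections $a_j$ of ${\rm Hom}_{\R}(S^+,S^-)$ and
$\eta_j$ of $S^-$ over $B_j$. Data converge if the metrics converge in
$C^\infty$ and the sections converge uniformly. Using the identification above
and extending by zero, put
\[
\D=D_A+\sum_jt_ja_j,\qquad \eta=\sum_jt_j\eta_j.
\]
A \emph{solution} is a gauge class of triples $(A,u,[\Phi:s])$, where $(A,u)$
has charge $k$, $[\Phi:s]$ lies in the real projective space of
$L^2_1(\Sp^+)\oplus\R$, and
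\begin{equation}\label{eq}
F_A^+=0,\qquad \sigma_i(A|_{K_i},u(y_i))=0\quad(1\le i\le n),\qquad
\D\Phi+s\eta=0.
\end{equation}
\end{defn}

By \eqref{dims} the expected dimension is $2(b_2-n)$. A solution is
\emph{non-degenerate} if $H^2_A=0$ and the remaining equations vanish
transversely there.

\begin{remark}
The four-dimensional form of Lim's equations is $F_A^+=\{\Phi\cdot\Phi\}_0$,
$D_A\Phi=0$. Replacing $\Phi$ by $\epsilon\Phi$ and letting $\epsilon\to0$
leaves $F_A^+=0$, $D_A\Phi=0$. In \eqref{eq} we have added a source, which
makes sense because of the framing.
\end{remark}

\begin{defn}
An \emph{ideal solution} consists of a finite set $\Delta\subset X$, an
instanton $A$ of charge $\kappa\le k-|\Delta|$, a unit section $u$ of $\Sp^+$
which is parallel on each component of $\Gamma\setminus\Delta$, numbers
$t_j\in[0,1]$, and a point $[\Phi:s]$. We require that
\begin{enumerate}
\item $t_j=0$ if $\Delta$ meets $B_j$, and \eqref{cutoff} holds if $\Delta$
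misses $B_j'$;
\item $\sigma_i(A|_{K_i},u(y_i))=0$ if $\Delta$ misses $K_i$;
\item $\D\Phi+s\eta=0$.
\end{enumerate}
The data are \emph{regular} if every ideal solution has $\kappa=k$, and so is
a solution, and every solution is non-degenerate.
\end{defn}

\begin{prop}\label{cpt}
Given a convergent sequence of data, any sequence of solutions has a
subsequence converging to an ideal solution for the limiting data. If the
limit has charge $k$, the convergence is in the ordinary topology.
\end{prop}

\begin{prop}\label{generic}
Let $X$ be admissible and $n\ge b_2$. Then regular data for which $s\neq0$ at
every solution are dense. If $n>b_2$, regular data have no ideal solutions.
If $n=b_2$, they have finitely many solutions, and the parity of this number
depends only on the layout.
\end{prop}

We prove these two propositions in sections~\ref{compact} and~\ref{pert}
respectively.

\section{Definition of the invariant and main results}\label{results}

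Let $X$ be admissible and $n=b_2(X)$. Define
\[
I(X;x_1,\dots,x_n)\in\Z/2
\]
to be the number of solutions of \eqref{eq} for regular data. One may think of
it as the value of $\mu(x_1)\cdots\mu(x_n)\,w_{b^+}(-{\rm index}\,D)$ on
$\M_k$.

\begin{prop}\label{welldef}
The number $I(X;x_1,\dots,x_n)$ is independent of the layout. It is additive
in each $x_i$, and it is unchanged when the order of the $x_i$ is reversed.
\end{prop}

\begin{theorem}\label{thm1}
Let $X$ be a closed simply connected non-spin 4--manifold with $b^+\ge2$. Then
$I(X;x_1,\dots,x_n)=1$ if $x_1,\dots,x_n$ reduce to a basis of $H_2(X;\Z/2)$,
and $I(X;x_1,\dots,x_n)=0$ otherwise.
\end{theorem}

Thus $I$ does not distinguish smooth structures. Its use is that it produces
instantons. Taubes \cite{T1,T2} proved that instantons exist when the charge
is large enough. For $w_2=w_2(X)$ we obtain an optimal bound on the least
charge.

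\begin{cor}\label{exist}
Every Riemannian metric on a closed simply connected non-spin 4--manifold $X$
admits an anti-self-dual $SO(3)$--connection with $w_2=w_2(X)$ and
$-p_1\le3b^++b^-$. Every connected sum of copies of $\CP$ and $\CPb$ has
metrics for which this bound cannot be lowered.
\end{cor}

For $p\ge1$ we orient $L(p,1)$ as the boundary of the disc bundle of Euler
number $-p$ over $S^2$.

\begin{theorem}\label{thm2}
{\rm(i)} Let $X$ be any closed simply connected 4--manifold. Suppose that $X$
contains $m$ disjoint smoothly embedded spheres, with self-intersections
$p_i\ge0$, which are linearly independent in $H_2(X;\Z/2)$. Then
\[
4m-\sum_{p_i\ {\rm odd}}\frac1{p_i}\le 3b^+(X)+b^-(X).
\]
{\rm(ii)} Let $W$ be any compact 4--manifold whose boundary is the disjoint
union, or the connected sum, of $L(p_1,1),\dots,L(p_m,1)$. Let $\tau(W)$ be
the dimension of ${\rm Tors}\,H_1(W;\Z)\otimes\Z/2$. Then
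\[
m-\sum_{p_i\ {\rm odd}}\frac1{p_i}\le 3b^+(W)+b^-(W)+4\tau(W).
\]
\end{theorem}

\begin{remark}
Part (ii) is false for topological 4--manifolds. If the $p_i$ are pairwise
coprime then the connected sum has cyclic first homology, so it bounds a
simply connected topological 4--manifold with $b_2\le2$
\cite[Corollary 4.2]{Ed}.
\end{remark}

A singular point of type $A_{p-1}$ is one modelled, with its orientation, on
the quotient of $\C^2$ by the matrices ${\rm diag}(\omega,\omega^{-1})$ with
$\omega^p=1$. If an orbifold $O$ has singular points of types $A_{p_i-1}$, its
orbifold Euler characteristic is $e_{\rm orb}(O)=e(O)-\sum(1-1/p_i)$.

\begin{cor}\label{bmy}
Let $O$ be a closed oriented smooth 4--orbifold whose singular points are all
of type $A$, and whose smooth locus has $H_1(\,\cdot\,;\Z/2)=0$. Then
$e_{\rm orb}(O)\ge2-2b^+(O)$. In particular $e_{\rm orb}(O)\ge0$ if $b^+(O)=1$.
\end{cor}

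\begin{remark}
Boundary sums of disc bundles show that the coefficient of $b^-$ in
Theorem~\ref{thm2}(ii) is optimal. For $b^+$, divide $\CP$ by the group
$(\Z/3)^2$ generated by ${\rm diag}(1,e^{2\pi i/3},e^{4\pi i/3})$ and the cyclic
permutation of coordinates. The quotient has $b^+=1$, $b^-=0$ and four points
of type $A_2$, which is the most that Corollary~\ref{bmy} allows. So the
coefficient 3 cannot be lowered below $8/3$.
\end{remark}

Define $s_1=2$ and $s_{j+1}=s_1\cdots s_j+1$. For $N\ge3$ let
$Y_N=\Sigma(s_1,\dots,s_N)$ be the Seifert fibred integral homology sphere,
oriented as the link of a singularity.

\begin{cor}\label{seifert}
If $\partial W=Y_N$ and $H_1(W;\Z)$ has no 2--torsion, then
$3b^+(W)+b^-(W)\ge N-3$. Consequently no 3--manifold homology cobordant to
$Y_N$ is integral surgery on a link in $S^3$ with fewer than $(N-3)/3$
components.
\end{cor}

This is close to sharp, since $Y_N$ bounds a simply connected negative
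definite manifold with $b_2=N-2$.

Theorem~\ref{thm1} is proved in section~\ref{proof1}. Theorem~\ref{thm2} and
the three corollaries are proved in section~\ref{proof2}.

\section{Compactness}\label{compact}

We use Uhlenbeck's theorems in the following form \cite[\S4.4]{DK}. Suppose
that metrics on a 4--manifold, possibly open, converge on compact sets. A
sequence of instantons of bounded energy then has a subsequence which
converges, modulo gauge, in $C^\infty$ on compact sets away from a finite set
$\Delta$. Energy at least 1 concentrates at each point of $\Delta$. An
instanton of finite energy on a punctured ball extends over the puncture.
Neither passing to the limit nor extending changes $w_2$.

\begin{proof}[Proof of Proposition~\ref{cpt}]
Let $(A_\nu,u_\nu,[\Phi_\nu:s_\nu])$ be the solutions. We pass to subsequences
freely. Then $A_\nu\to A$ away from $\Delta$, and the charge of $A$ is at most
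$k-|\Delta|$. Since the unit sphere is compact, $u_\nu$ converges to a parallel
unit section on each component of $\Gamma\setminus\Delta$. The numbers
$t_{j,\nu}$ converge as well.

If $\Delta$ meets $B_j$ then $t_{j,\nu}=0$ for large $\nu$. Otherwise the
identifications of $S^\pm$ with $\Sp^\pm$ over $B_j$ converge uniformly.
Equation \eqref{cutoff} passes to the limit if $\Delta$ misses $B_j'$, and the
equation $\sigma_i=0$ does so if $\Delta$ misses $K_i$.

Normalize so that $\|\Phi_\nu\|_{L^2}^2+s_\nu^2=1$. By \eqref{eq},
$D_{A_\nu}\Phi_\nu$ is bounded in $L^2$. By \eqref{weitz} the same is true of
$\nabla_{A_\nu}\Phi_\nu$. The Kato and Sobolev inequalities now bound $\Phi_\nu$
in $L^4$, so no $L^2$--mass concentrates at $\Delta$. Hence $(\Phi_\nu,s_\nu)$
converges away from $\Delta$, weakly in $L^2_1$ and strongly in $L^2$, to a
pair $(\Phi,s)$ of norm 1.

We have $\Phi\in L^4$ and $\nabla_A\Phi\in L^2$ on $X\setminus\Delta$. Cutting
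off near $\Delta$, with functions whose gradients are bounded in $L^4$, shows
that $\Phi\in L^2_1(X)$. Thus $\D\Phi+s\eta=0$ on $X$. If $A$ has charge $k$
then $\Delta$ is empty, and the elliptic estimate makes $\Phi_\nu$ converge
strongly in $L^2_1$.
\end{proof}

\section{Construction of perturbations}\label{pert}

\begin{proof}[Proof of Proposition~\ref{generic}]
There are no flat connections, since $w_2(X)\neq0$. By the generic metrics
theorem \cite[\S4.3]{DK}, for a generic metric every instanton is irreducible
and has $H^2_A=0$. Over the interior of a generic path of metrics with given
endpoints there are no reducibles, and the parametrized moduli spaces are cut
out transversely. This uses $b^+\ge2$, except that $\CP$ has no reducibles for
any metric. Fix a generic metric.

\textbf{Step 1}\quad
We count dimensions. The \emph{type} of an ideal solution records its charge
$\kappa=k-l$ and which of the sets $K_i$, $B_j$, $B_j'$ meet $\Delta$. It also
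records how the components of $\Gamma\setminus\Delta$ partition those points
$y_i$ and $c_j$ for which $K_i$ and $B_j$ miss $\Delta$. There are finitely
many types.

For a given type, let $r$ be the number of parts of the partition. Let $f$ be
the number of $j$ for which $\Delta$ meets $B_j'$ but not $B_j$, and let $d$ be
the number of carriers which meet $\Delta$. Consider the manifold $P$ of gauge
classes of an instanton of charge $\kappa$, one framing for each of the $r$
parts, and $f$ free real numbers $t_j$. Its dimension is
$8\kappa-3b^++3(r-1)+f$. The equations for an ideal solution of this type make
sense over all of $P$, with no further reference to $\Delta$. By
Lemma~\ref{index} their index is
\[
2(b_2-n)-7l+\bigl(3(r-1)+f+2d\bigr).
\]
Now $r-1\le|\Delta\cap\Gamma|$. By Definition~\ref{layout}, a point of $\Delta$
on $\Gamma$ contributes at most $3+2$ to the last bracket, and any other point
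contributes at most $4$. Since $|\Delta|\le l$, the index is at most
\begin{equation}\label{bound}
2(b_2-n)-2l.
\end{equation}

\textbf{Step 2}\quad
We make all these equations transverse. Vary each $\sigma_i$ in a separable
Banach space of bounded smooth sections which spans every fibre, and vary the
$a_j$ and $\eta_j$ freely. At most $k$ of the balls $B_j'$ meet $\Delta$, and
fewer than $4k$ of them contain energy greater than $\frac14$. So at every
point of $P$ there is a $j$ with $t_j=1$.

Consider an element of the cokernel of the total linearization at a zero. The
variations of the $\sigma_i$ reduce it to a spinor $\Psi$. The other
variations give $\D^*\Psi=0$ and
\[
\int_{B_j}\langle\Psi,\;\delta a_j\,\Phi+s\,\delta\eta_j\rangle=0
\quad\text{for all }\delta a_j,\ \delta\eta_j.
\]
An element of the kernel of a Dirac operator with a bounded potential is
continuous, and it is zero if it vanishes on an open set \cite{BMW}. If
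$s\ne0$ then $\Psi$ vanishes on $B_j$. If $s=0$ then $\D\Phi=0$, so $\Phi$ is
nowhere zero on some open subset of $B_j$, and $\Psi$ vanishes there. In both
cases $\Psi=0$.

By the Sard--Smale theorem, generic data are transverse for every type. The
same argument applies on the locus $s=0$, where the index is smaller by one.
Together with \eqref{bound} this shows that generic data are regular and have
$s\ne0$ at every solution. If $n>b_2$, a non-degenerate solution cannot exist.
If $n=b_2$, finiteness follows from Proposition~\ref{cpt}.

\textbf{Step 3}\quad
Let $n=b_2$ and join two sets of regular data by a generic path. Over its
interior the types with $l\ge1$ have index at most $-1$, so they do not occur.
By Proposition~\ref{cpt} the solutions form a compact 1--manifold, whose
boundary consists of the solutions at the two ends.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{welldef}]
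Two changes of layout preserve the count. The first is to add balls, because
regular data remain regular when extended by zero. The second is to enlarge a
carrier. Indeed, sections pulled back from the smaller carrier span every
fibre, so they suffice in Step 2 above. The resulting data are regular for
both layouts and have the same solutions.

Consider two layouts with the same arc, base points and balls. Shrink each
carrier to a thin neighbourhood of a surface and an arc to its base point, all
in general position. Fix $i$. Consider the points which lie in two carriers
with distinct indices other than $i$, or in $\Gamma$ and one such carrier.
They are contained in finitely many small disjoint balls which miss both
choices of $K_i$. Delete from $X$ the interiors of these balls and of slight
enlargements of the $B_j'$. The remainder $K$ has $H_2(K)=H_2(X)$. It is an
allowed $i$th carrier, and it contains both choices of $K_i$. So we can change
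the carriers one at a time without changing the count.

Given two systems of balls, there is a third which is disjoint from both and
lies near $y_1$. Adding and removing systems shows that the count is
independent of the balls. Any two arcs with $n$ ordered points are ambient
isotopic, so the count is independent of the layout. Reversing $\Gamma$
reverses the order of the $x_i$.

For additivity use the carrier $K$ above, on which
$\LL_{x+x'}\cong\LL_x\otimes\LL_{x'}$. For generic sections $\sigma$ and
$\sigma'$ both systems are regular. They have no common solution, since the
system with both conditions has index $-2$. Then $\sigma\otimes\sigma'$ gives
regular data, and its set of solutions is the disjoint union of the two.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{proof1}

In this section $Z$ is $\CP$ or $\CPb$ with the Fubini--Study metric, and $z$
generates $H_2(Z;\Z)$. Then $k(Z)$ is $\frac34$ or $\frac14$ respectively. Every
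instanton on $Z$ has charge at least $k(Z)$, because its charge is
non-negative and congruent to $k(Z)$ mod 1. By \eqref{weitz}, $\ker D_A=0$ for
every instanton.

Wherever $\D$ is injective, the spaces $\CC=\ker\D^*$ form a vector bundle.
There the equation $\D\Phi+s\eta=0$ is solvable exactly when the projection of
$\eta$ to $\CC$ vanishes. In that case $[\Phi:s]$ is unique and $s\neq0$.

\begin{lemma}\label{planes}
The space $\M_Z=\M_{k(Z)}(Z)$ is a closed manifold on which $H^2_A=0$. The mod 2
Euler number of $\LL_z\oplus\ker D_A^*$ over $\M_Z$ is 1.
\end{lemma}

\begin{proof}
On $\CP$ there is exactly one instanton of charge $\frac34$, the one which comes
from the tangent bundle. It is irreducible and has $H^2_A=0$
\cite[\S4.1]{DK}. So $\M_Z=S^3/\pm1=\mathbf{RP}^3$. Let $\xi$ be the non-trivial
real line bundle over it and put $v=w_1(\xi)$. The index of $D_A$ is $-1$, and
$-1\in\G$ acts on spinors by $-1$. Hence $\ker D_A^*=\xi$, and the universal
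spinor bundle is $\xi\otimes\Sp^+$. Modulo 2,
\[
\mu(z)=w_4(\xi\otimes\Sp^+)/z=\langle w_2(\Sp^+),z\rangle\,v^2=v^2.
\]
The Euler number is $\langle v^3,[\mathbf{RP}^3]\rangle=1$.

The manifold $\CPb$ is anti-self-dual with positive scalar curvature, so
$H^2_A=0$ for every instanton \cite{AHS}. Irreducibles of charge $\frac14$ would
form a manifold of dimension $-1$, so there are none. This leaves the
reducible on $\R\oplus L$ with $\langle c_1(L),z\rangle=1$, for which $D_A$ has
index 0 and is invertible. Here $\Sp^+$ is the complex spinor bundle with
determinant $L$, and the stabilizer $U(1)$ acts on it by scalars. So
$\M_Z=\mathbf{CP}^1$ and the universal spinor bundle is
$\OO(\pm1)\otimes_{\C}\Sp^+$. From its second Chern class,
$\langle\mu(z),[\mathbf{CP}^1]\rangle=\pm\langle c_1(L),z\rangle=\pm1$.
\end{proof}

On $Z$ choose an arc, a carrier for $z$, and one ball so small that $t_1=1$ on
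$\M_Z$. Take $a_1=0$, and take $\sigma$ and $\eta_1$ generic. By the argument of
Step 2 in section~\ref{pert} and by Lemma~\ref{planes}, the equations
\eqref{eq} then have an odd number of solutions, all non-degenerate. For
$Z=\CP$ we can add balls with zero perturbation to get a layout. These data
are regular because $k<1$. Therefore
\begin{equation}\label{base}
I(\CP;z)=1.
\end{equation}

\begin{prop}\label{sum}
Suppose that $X$ and $X\#Z$ are admissible. Let $n=b_2(X)$ and
$x_1,\dots,x_{n+1}\in H_2(X;\Z)$. Then
\begin{align}
I(X\#Z;x_1,\dots,x_n,z)&=I(X;x_1,\dots,x_n),\label{sum1}\\
I(X\#Z;x_1,\dots,x_n,x_{n+1})&=0.\label{sum2}
\end{align}
\end{prop}

\begin{proof}
\textbf{Step 1}\quad
On $X$ choose a layout with more than $5k(X\#Z)$ balls, for $x_1,\dots,x_n$ in
the case of \eqref{sum1} and for $x_1,\dots,x_{n+1}$ in the case of
\eqref{sum2}. Choose regular data with $s\neq0$ at every solution. In the first
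case equip $Z$ with the choices made above. In the second case give $Z$ only
its metric.

Puncture $X$ and $Z$ away from the arcs, carriers and balls. Change the metrics
conformally near the punctures, so that the ends are asymptotic to the round
cylinder. Join the ends by a neck of length $2T$ to form $X_T\cong X\#Z$. In
the first case, also join the two arcs along a line through the neck. This
gives a layout on $X_T$. By Proposition~\ref{generic} we can choose regular
data on $X_T$ which differ by $O(e^{-T})$ from those on the two punctured
manifolds.

The scalar curvature is at least 1 outside a fixed compact subset $X_0$ of the
two punctured manifolds. So for instantons on $X_T$, \eqref{weitz} gives
\begin{equation}\label{neck}
\|\nabla_A\Phi\|^2_{L^2}+\|\Phi\|^2_{L^2}\le
C\bigl(\|\D\Phi\|^2_{L^2}+\|\Phi\|^2_{L^2(X_0)}\bigr)
\end{equation}
with $C$ independent of $A$ and $T$.

By conformal covariance, an $L^2$ harmonic spinor on an end corresponds to a
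harmonic spinor $\phi$ on a punctured ball with $\int|\phi|^2/|x|<\infty$. Then
$D_A\phi$ is a distribution in $L^2_{-1}$ supported at a point, so it is zero
and $\phi$ extends. Conversely every smooth $\phi$ satisfies this bound. Thus
$L^2$ solutions of the Dirac equations and their adjoints on the punctured
manifolds are the same as solutions on $X$ and $Z$.

\textbf{Step 2}\quad
Take solutions on $X_T$ for a sequence $T\to\infty$, normalized by
$s^2+\|\Phi\|^2_{L^2(X_0)}=1$. With \eqref{neck} in place of \eqref{weitz}, the
proof of Proposition~\ref{cpt} applies on the punctured manifolds. It yields
limiting instantons $A_X$ and $A_Z$ and a non-zero triple $(\Phi_X,\Phi_Z,s)$.
If $s=0$ then $\Phi_Z$ is harmonic, hence zero. So $(\Phi_X,s)\ne0$. The charge
of $A_Z$ is at least $k(Z)$, and
\[
k(X\#Z)=k(X)+k(Z).
\]
The limit on $X$ is therefore an ideal solution.

In the second case there are no ideal solutions on $X$. So $X_T$ has no
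solutions for large $T$, which proves \eqref{sum2}.

In the first case the limit on $X$ has charge $k(X)$. So $A_Z$ has charge
$k(Z)$ and no energy is lost anywhere. The limit is a pair consisting of a
solution on $X$ and a solution on $Z$. There is an odd number of solutions on
$Z$. It therefore suffices to show that, for large $T$, an odd number of
solutions on $X_T$ lie near each such pair.

\textbf{Step 3}\quad
At the given pair, $\D$ is injective on both $X$ and $Z$, since a kernel would
give a solution with $s=0$. Let $U\subset\M_{k(X)}(X)\times\M_Z$ be a small
closed ball around the pair on which this remains true and $H^2_A=0$. The
sections $\sigma_i$ and the projections of $\eta$ form a section $f$ of
\[
\LL_{x_1}\oplus\dots\oplus\LL_{x_n}\oplus\LL_z\oplus\CC_X\oplus\CC_Z
\]
over $U$. It has a single zero, which is transverse.

We use the gluing theorem for instantons \cite[\S\S7.2--7.3]{DK},
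\cite[\S4.4]{D2}, with the gluing parameter fixed by matching the two framings.
It gives, for large $T$, codimension zero embeddings
$G_T\colon U\to\M_{k(X\#Z)}(X_T)$ with two properties. First,
$G_T(\zeta)\to\zeta$ as $T\to\infty$, uniformly in $\zeta\in U$. Here convergence
means $C^\infty$ convergence of $(A,u)$, modulo gauge, on compact subsets of
the punctured manifolds. Second, any sequence of framed instantons of this
charge which converges to an interior point of $U$ eventually lies in the image
of $G_T$. So we must count the solutions in $G_T(U)$.

On $G_T(U)$ we have, for large $T$,
\begin{equation}\label{inj}
\|\Phi\|_{L^2}\le C\|\D\Phi\|_{L^2}
\end{equation}
with a uniform constant. Otherwise there would be spinors of norm 1 with
$\D\Phi\to0$. By \eqref{neck} their norms on $X_0$ would be bounded below, and a
subsequence would converge to a non-zero element of $\ker\D$ at some point of
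$U$. Hence the solutions in $G_T(U)$ are the zeros of the corresponding section
$f_T$. The cokernel bundle $\CC_T$ has rank $b^+(X\#Z)$, which is also the rank
of $\CC_X\oplus\CC_Z$.

Let $\Psi$ be a unit vector in $\CC_X\oplus\CC_Z$. Cut it off along the ends, at
a distance which tends to infinity sufficiently slowly with $T$. This gives a
spinor $\Psi'$ on $X_T$ with $\|\Psi'\|\to1$ and $\|\D^*\Psi'\|\to0$, uniformly
in $\Psi$ and in $\zeta\in U$. Write $\Psi'=\Psi_T+\D\Phi$ with $\Psi_T\in\CC_T$.
By \eqref{inj},
\[
\|\D\Phi\|^2=\langle\Phi,\D^*\Psi'\rangle\le C\|\D\Phi\|\,\|\D^*\Psi'\|,
\]
so $\|\Psi'-\Psi_T\|\to0$. Thus $\Psi\mapsto\Psi_T$ is a bundle isomorphism for
large $T$. The source is supported in a fixed compact set, so
$\langle\eta,\Psi_T\rangle\to\langle\eta,\Psi\rangle$ uniformly. The restrictions
of $G_T(\zeta)$ to the carriers also converge uniformly, and this lets us
identify the line bundles.

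Under these identifications $f_T\circ G_T\to f$ uniformly on $U$. For large $T$
the two sections therefore have the same mod 2 degree on $\partial U$, namely 1.
The zeros of $f_T$ are non-degenerate, so there is an odd number of them. This
proves \eqref{sum1}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm1}]
Wall \cite{W1,W2} proved that closed simply connected 4--manifolds with
isomorphic intersection forms become diffeomorphic after connected sum with
enough copies of $S^2\times S^2$. He also proved that on a non-spin simply
connected manifold, summing with $S^2\times S^2$ is the same as summing with
$\CP\#\CPb$. Odd indefinite unimodular forms are diagonal. So there are
$Z_1,\dots,Z_m\in\{\CP,\CPb\}$ such that
\[
X'=X\#Z_1\#\cdots\#Z_m
\]
is diffeomorphic, preserving orientation, to a connected sum of copies of $\CP$
and $\CPb$. Let $z_i$ generate $H_2(Z_i)$, and let $e_1,\dots,e_{n+m}$ be the
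basis of $H_2(X')$ given by this second decomposition.

Add two more copies of $\CP$, with generators $h_1$ and $h_2$. By \eqref{sum1}
and invariance under reversal of order,
\[
I(X;x_1,\dots,x_n)=I(2\CP\#X';h_1,h_2,x_1,\dots,x_n,z_1,\dots,z_m).
\]
Expand the last $n+m$ arguments in the basis $e_i$. A term in which some $e_i$
does not occur vanishes by \eqref{sum2}. In each remaining term the $e_i$ occur
once each, in some order. We remove the corresponding summands one at a time by
\eqref{sum1}, starting with the last. The two copies of $\CP$ keep all the
manifolds involved admissible. The term is thus equal to $I(2\CP;h_1,h_2)$,
which is 1 by \eqref{sum1} and \eqref{base}.

So $I(X;x_1,\dots,x_n)$ is the mod 2 determinant of
$(x_1,\dots,x_n,z_1,\dots,z_m)$ in the basis $e_i$. This is non-zero exactly
when the $x_i$ reduce to a basis of $H_2(X;\Z/2)$.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{proof2}

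The idea is that a positive class adds only $\frac34$ to $k(X)$, whereas for a
suitable metric the neighbourhood of a sphere of large self-intersection holds
energy close to 1.

For $p\ge1$ give the weighted projective plane $\mathbf P(1,1,p)$ an orbifold
K\"ahler metric, and let $Q_p$ be the complement of the point $[0:0:1]$. Let
$Q_0$ be $S^2\times\R^2$ with a cylindrical end. In each case $Q_p$ is
diffeomorphic to the open disc bundle of Euler number $p$ over $S^2$.

\begin{lemma}\label{energy}
Let $A$ be an anti-self-dual $SO(3)$--connection on $Q_p$ with $w_2=w_2(Q_p)$
and finite energy $\kappa$. If $p$ is odd then $\kappa\ge1-1/(4p)$. If $p$ is
even and $A$ is not flat then $\kappa\ge1$.
\end{lemma}

\begin{proof}
If $p=0$ then $A$ lifts to $SU(2)$. On a sequence of slices going down the end
it converges, modulo gauge, to a flat connection on $S^1\times S^2$. Such a
connection is joined to the trivial one through flat connections, so its
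Chern--Simons invariant is zero. Hence $\kappa$ is a positive integer.

Now let $p\ge1$, and let $\epsilon\in\{0,1\}$ be the parity of $p$. Lift $A$ to a
$U(2)$--bundle $E$ with determinant $\OO(-\epsilon)$, using a connection on the
determinant with harmonic curvature. Remove the singularity in the orbifold
chart at $[0:0:1]$. The action of $\Z/p$ preserves the connection, so it extends
over the origin. Then $E$ is a holomorphic orbifold bundle on
$\mathbf P(1,1,p)$ with a Hermitian--Einstein connection, and
$\kappa=c_2(E)-c_1(E)^2/4$.

By the Bochner formula, a Hermitian--Einstein bundle of negative degree has no
holomorphic sections, and in degree zero its holomorphic sections are parallel.
For $\epsilon=0$ a non-zero parallel section would make $A$ flat. So $H^0(E)=0$.
The canonical bundle is $\OO(-p-2)$ and $E^*(-p-2)$ has negative degree, so
$H^2(E)=0$ by Serre duality. Thus the holomorphic Euler characteristic
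satisfies $\chi(E)\le0$.

The isotropy representation of $E$ at $[0:0:1]$ agrees with that of
\[
E_0=\OO(a)\oplus\OO(-a-\epsilon)
\]
for some $a$. The integer $c=2a+\epsilon$ may be changed in sign and by
multiples of $2p$, so we may assume $0\le c\le p$. Since $c_1(\OO(1))^2=1/p$,
\[
c_2(E_0)-\frac{c_1(E_0)^2}4=-\frac{c^2}{4p}.
\]
The bundles $\OO(j)$ have $H^1=0$, and their sections are the weighted
homogeneous polynomials of degree $j$ \cite{Dol}. Hence $\chi(E_0)\ge a+1$.

Kawasaki's Riemann--Roch theorem \cite{Ka} expresses $\chi$ as
$\int{\rm ch}\cdot{\rm td}$ plus a term which depends only on the isotropy
representation. The bundles $E$ and $E_0$ have the same rank, first Chern class
and isotropy. So $\chi(E_0)-\chi(E)=c_2(E)-c_2(E_0)$, and therefore
\[
\kappa\ge a+1-\frac{c^2}{4p}.
\]
If $c=1$ the right side is $1-1/(4p)$. In all cases it is at least
$a+1-c/4=1+(c-2\epsilon)/4$. This is at least 1 if $\epsilon=0$, or if
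$\epsilon=1$ and $c\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}(i)]
Summing $X$ with $\CP$ and adding a projective line to the spheres increases
both sides by 3. Doing this twice, we may assume that $X$ is non-spin with
$b^+\ge2$. Extend the classes of the spheres $\Sigma_1,\dots,\Sigma_m$ to
classes $x_1,\dots,x_n$ which reduce to a basis of $H_2(X;\Z/2)$. Choose a
layout in which $K_i$, for $i\le m$, is a thin closed tubular neighbourhood
$N_i$ of $\Sigma_i$ together with a thickened arc to $y_i$.

Restricting connections, and transporting the unit vector along this arc,
defines a map $\rho_i\colon\B(K_i)\to\B(N_i)$. (We use a fixed metric for the
transport.) The bundle $\LL_{x_i}$ is pulled back by $\rho_i$. If $p_i$ is even,
the flat connections form a single point $\theta_i\in\B(N_i)$. In that case
choose $\sigma_i$ to be the pull-back of a section which has norm 1 on a
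neighbourhood $\mathcal U_i$ of $\theta_i$.

Identify disjoint open tubular neighbourhoods of the spheres, containing the
$N_i$, with the manifolds $Q_{p_i}$. By Proposition~\ref{generic} there is a
sequence of regular data whose metrics converge to the model metrics on compact
subsets of the $Q_{p_i}$, and whose sections are within $\frac12$ of those just
chosen. By Theorem~\ref{thm1} each set of data has a solution. We obtain
instantons $A_\nu$ of energy $k(X)$ whose framed restrictions to $N_i$ lie
outside $\mathcal U_i$ whenever $p_i$ is even.

Pass to Uhlenbeck limits on the $Q_{p_i}$. If energy concentrates at a point of
$Q_{p_i}$, then $Q_{p_i}$ holds energy at least 1 in the limit. Otherwise the
convergence is smooth on $N_i$. For even $p_i$ the limit is then not flat, since
the restrictions avoid $\mathcal U_i$. So Lemma~\ref{energy} applies for either
parity. Adding up the energies gives
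\[
\frac{3b^+(X)+b^-(X)}4\ge m-\sum_{p_i\ {\rm odd}}\frac1{4p_i}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}(ii)]
Attaching 3--handles turns the connected sum into the disjoint union without
changing $H_1$ or $b^\pm$, so we treat the disjoint union. Surgery on a loop
preserves the signature and adds 2 to the Euler characteristic. The boundary
consists of rational homology spheres. It follows that surgery on a loop of
infinite order in $H_1$ leaves $b^\pm$ unchanged, while surgery on a loop of
finite order adds 1 to both.

Perform surgery on a basis of the free part of $H_1(W)$, and then on $\tau(W)$
further loops which kill $H_1(\,\cdot\,;\Z/2)$. This leaves
$3b^++b^-+4\tau$ unchanged. We may therefore assume that $H_1(W;\Z/2)=0$.

Now perform surgery on $l$ loops which generate $\pi_1(W)$. Cap off each
$L(p_i,1)$ with the disc bundle of Euler number $+p_i$. The result is a closed
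simply connected manifold $X$ with
\[
b^+(X)=b^+(W)+l+m,\qquad b^-(X)=b^-(W)+l.
\]
It contains the $m$ zero sections and the $l$ belt spheres of the surgeries,
which have self-intersection 0. These spheres are disjoint, and their
complement has $H_1(\,\cdot\,;\Z/2)=0$. So each meridian bounds mod 2 in the
complement. This gives a mod 2 cycle which meets the corresponding sphere once
and misses the others. The spheres are therefore independent mod 2, and part
(i) gives
\[
4(m+l)-\sum_{p_i\ {\rm odd}}\frac1{p_i}\le3b^+(W)+b^-(W)+4l+3m.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{exist}]
On $X\#2\CP$ take regular data whose metrics converge to the given metric on $X$
minus two points, and to the Fubini--Study metric on the two punctured copies of
$\CP$. Theorem~\ref{thm1} gives instantons of charge $k(X)+\frac32$. In the
Uhlenbeck limit each $\CP$ holds energy at least $\frac34$. So the limit on $X$
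has charge at most $k(X)$.

On a connected sum of copies of $\CP$ and $\CPb$, take metrics converging to the
Fubini--Study metric on each punctured summand $Z$. In any Uhlenbeck limit, $Z$
holds energy at least $k(Z)$. So only finitely many of these metrics have an
instanton of charge at most $k(X)-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{bmy}]
The link of a point of type $A_{p-1}$ is $-L(p,1)$. Removing cone
neighbourhoods of the singular points therefore leaves a manifold $W$ as in
Theorem~\ref{thm2}(ii), with $b_1=\tau=0$. Hence
$\sum(1-1/p_i)\le3b^++b^-$, while $e(O)=2+b^++b^-$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{seifert}]
We have $\sum_{j\le N}1/s_j=1-1/(s_1\cdots s_N)$. So $Y_N$ bounds the negative
definite star-shaped plumbing with central weight $-1$ and $N$ leaves of
weights $-s_j$. Three blow-downs give the filling with $b_2=N-2$ mentioned in
section~\ref{results}.

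Let $C$ be the complement in the plumbing of neighbourhoods of the $N$ leaf
spheres. It is negative definite with $b_2=1$. Also $H_1(C;\Z)=0$, because the
leaves are part of a basis of a unimodular lattice. The boundary of
$W\cup_{Y_N}(-C)$ is the disjoint union of the $L(s_j,1)$.
Theorem~\ref{thm2}(ii) gives
\[
N-\sum_{j=2}^N\frac1{s_j}\le3\bigl(b^+(W)+1\bigr)+b^-(W).
\]
The sum on the left is less than $\frac12$, so $3b^+(W)+b^-(W)\ge N-3$. For the
last assertion, let $W$ be the union of the trace of the surgery and the
homology cobordism.
\end{proof}

\end{document}
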